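\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\p{\partial}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\jp[1]{\langle #1\rangle}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Proof[1]{\noindent{\sl Proof of #1.}\ }
\newcommand\done{\hfill$\square$\bigskip}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Optimal regularity and decay for variable coefficient\\ ultrahyperbolic Schr\"odinger flows}
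\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{INTRODUCTION}

The subject of this paper is the initial value problem (IVP)
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
\p_tu=i\cL u+\vec b_1(x)\cdot\nabla u+\vec b_2(x)\cdot\nabla\bar u+c_1(x)u+c_2(x)\bar u+P(u,\bar u,\nabla u,\nabla\bar u),\\
u(x,0)=u_0(x),
\end{array}\right.
\end{equation}
for a scalar function $u$, with $x\in\R^n$ and $n\ge2$. Here $\cL=\sum\p_j(a_{jk}(x)\p_k)$, the matrix $A(x)=(a_{jk}(x))$ is real, symmetric and invertible, of any signature, and $P$ is a polynomial of degree $d$ which vanishes to second order at $0$. We assume:
\begin{itemize}
\item[(H1)] For some constant invertible matrix $A^0$ and some $\rho>1$, $\ |\p^\alpha(A-A^0)|\le C_\alpha\jp x^{-\rho-|\alpha|}$ for all $\alpha$.
\item[(H2)] Every forward bicharacteristic of $a(x,\xi)=A(x)\xi\cdot\xi$ with $\xi\neq0$ is unbounded in $x$.
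\item[(H3)] $c_j\in C_b^\infty$, $\vec b_j\in C^\infty$, and $\sup_L\int_L|\p^\alpha\vec b_j|<\infty$ for all $\alpha$, where $L$ runs over all straight lines.
\end{itemize}

C.~E.~Kenig, G.~Ponce, C.~Rolvung and L.~Vega \cite[Theorem 6.2.2]{KPRV} solved (\ref{ivp}) locally in time, in weighted Sobolev spaces with large indices, when $A-A^0$ and the $\vec b_j$ are rapidly decreasing. In their Remark 6.2.3 they raised the question of the optimal regularity and decay of $u_0$. We answer it for the class of all $P$ of a given degree, leaving aside one critical exponent. The main results are Theorems \ref{main} and \ref{sharp} in Section 5.

To describe them, let $u=\sum_{\lambda\ge1}u_\lambda$ be the Littlewood--Paley decomposition, and let $\cQ_\lambda$ be the family of cubes $\lambda(k+[0,1)^n)$, indexed by $k\in\Z^n$. Given a normed space $E$ of sequences on $\Z^n$ and a function norm $Z$, set
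\[
\|g\|_{E_\lambda Z}=\big\|(\|1_Qg\|_Z)_{Q\in\cQ_\lambda}\big\|_E,\qquad
\|u\|_{E^s}^2=\sum_\lambda\lambda^{2s}\|u_\lambda\|^2_{E_\lambda L^2}.
\]
Let $\ell^{2,\sigma}$ have the norm $\|\jp k^\sigma c_k\|_{\ell^2}$, and let $\cT$ have the norm
\[
\|c\|_\cT=\sup_L\ \sum\big\{|c_k|\,:\,k+[0,1)^n\text{ meets the line }L\big\}.
\]
The choices which interest us are
\begin{equation}\label{list}
E=\cT,\qquad E=\ell^1,\qquad E=\ell^{2,\sigma}\quad(0\le\sigma\le n/2).
\end{equation}
The corresponding spaces $E^s$ are $\mathcal DH^s$ of \cite{B,BT}, $l^1H^s$ of \cite{MMT1}, and
$H^{s,\sigma}=\{u\in H^s:\jp x^\sigma J^{s-\sigma}u\in L^2\}$, where $J=(1-\Delta)^{1/2}$. Note that $\ell^1\subset\cT$, and that $\ell^{2,\sigma}\subset\cT$ exactly when $\sigma>1/2$. For data of any size we prove the following.
\begin{itemize}
\item[(A)] If $s>n/2+1$ and $E\subset\cT$, then (\ref{ivp}) is locally well posed in $E^s$. This includes $\mathcal DH^s$ and $H^{s,\sigma}$ with $1/2<\sigma\le n/2$.
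\item[(B)] If $P$ has no quadratic terms, then (\ref{ivp}) is locally well posed in $H^s$ for
\[
s>s_d:=\frac n2+1-\frac1{d-1},
\]
which is the whole range above the scaling exponent.
\item[(C)] Both conditions in (A) are necessary: it fails for $s\le n/2+1$, and it fails whenever $E\not\subset\cT$. Statement (B) fails for $s<s_d$.
\end{itemize}

For constant coefficients and smooth data, the local theory of (\ref{ivp}) is due to Kenig, Ponce and Vega \cite{KPV1} for small data, to N.~Hayashi and T.~Ozawa \cite{HO} and H.~Chihara \cite{C} for large data in the elliptic case, and to Kenig, Ponce and Vega \cite{KPV2} in the ultrahyperbolic case. Decay is needed because of a condition of S.~Mizohata \cite{M}: if the linear equation with $\cL=\Delta$, $\vec b_2=0$ is well posed in $L^2$, then the integrals of $\im\vec b_1\cdot dx$ over segments are bounded.

After \cite{KPRV}, the regularity was lowered in several directions. For $\cL=\Delta$ and quadratic derivative nonlinearities, I.~Bejenaru \cite{B} (small data) and Bejenaru and D.~Tataru \cite{BT} (large data) proved (A) in $\mathcal DH^s$; in \cite{BT} the exponent was expected to be sharp. J.~Marzuola, J.~Metcalfe and Tataru \cite{MMT1,MMT3} treated quasilinear equations in $l^1H^s$, with ellipticity in the large data case. B.~Pineau and M.~Taylor \cite{PT} removed the ellipticity. Their work gives the best large data results known to us for indefinite $A$. For semilinear equations it requires $u_0\in l^1H^s$ with $s>n/2+2$, or $u_0\in H^s$ with $s>(n+3)/2$ when there are no quadratic terms. Lower exponents have been reached for small data, by B.~Wang and Y.~Wang \cite{WW} with constant coefficients and by M.~Ifrim, Pineau and Tataru \cite{IPT} for cubic quasilinear flows. Compared with \cite{PT}, (A) gains a full derivative and requires summability only along lines. Statement (B) gains a full derivative when $d=3$, and more than half a derivative for every $d$.

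The difficulty is already visible for $P=(\p_1u)^2$. The linearized equation has the first order coefficient $\p_1u$, and Bernstein's inequality gives
\[
\int_L|\nabla u_{0,\mu}|\lesssim\mu^{n/2+1}\|u_{0,\mu}\|_{\cT_\mu L^2}.
\]
Thus for $s>n/2+1$ this coefficient barely satisfies Mizohata's condition, and its derivatives need not. As in \cite{BT}, we put the frequencies $\mu\le\mu_0$ of the data into the linear operator. The remainder is $O(\mu_0^{-\delta})$, so we need a linear estimate whose constant does not depend on $\mu_0$.

This estimate is obtained in two steps. For smooth coefficients we combine an exponential multiplier of the type used by S.~Doi \cite{D} with an integrating factor which is even in $\xi$, as in \cite{KPRV}. Our factor satisfies the bounds of W.~Craig, T.~Kappeler and W.~Strauss \cite{CKS} for $|x|\lesssim h|\xi|$ and is modified elsewhere, so that it becomes an ordinary semiclassical symbol. Only its supremum then enters the constant. High frequency operator bounds are used for the same purpose in \cite{JO,PT}. In the second step we pass to rough weights, by means of the mass flux through hyperplanes and duality. The weights produced by the nonlinearity are controlled by a maximal function in $L^2_{x_j}L^\infty$. Pairing this norm with local smoothing goes back to \cite{KPV1} and \cite{IK}, and deriving it from short time parametrices follows the approach to Strichartz estimates in \cite{ST,BGT}.

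We do not treat $n=1$, quasilinear equations, or the endpoint $s=s_d$ in (B). When $A$ is positive definite, \cite{KPRV} also allows long range $A$ and nondecaying $\re\vec b_1$, $\vec b_2$; that variant is not covered here. Finally, (C) concerns the class of equations, and particular nonlinearities may behave better.

Section 2 introduces the weights. Section 3 studies the bicharacteristic flow and constructs the integrating factor. Section 4 contains the linear estimates, and Section 5 the proofs of (A), (B) and (C).

\section{A CLASS OF WEIGHTS}

\subsection{Notation and Pseudo-differential Operators}

The letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. Let $\theta$ be a smooth radial cutoff, $0\le\theta\le1$, equal to $1$ on $\{|x|\le1\}$ and to $0$ on $\{|x|\ge2\}$. Put $S_1=\theta(D)$, $S_\lambda=\theta(D/\lambda)-\theta(2D/\lambda)$ for $\lambda\ge2$, and $u_\lambda=S_\lambda u$. Time runs over $[0,T]$ with $T\le1$. We write $\|\cdot\|$ for the norm of $L^2(\R^n)$ and $\|\cdot\|_2$ for that of $L^2([0,T]\times\R^n)$. With $x'$ denoting the variables other than $x_j$, and with pointwise suprema, let
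\[
\|g\|_{\cM^p}=\max_j\big\|\sup_{t,x'}|g|\big\|_{L^p(dx_j)}.
\]

We write $\omega_\lambda(x)=\lambda^n\jp{\lambda x}^{-N}$, where $N$ may be taken as large as we like. If $v$ has spectrum in $|\xi|\lesssim\lambda$, then $|\p^\alpha v|\lesssim\lambda^{|\alpha|}\omega_\lambda*|v|$. Fix $\kappa$ with $1<\kappa<\min(\rho,2)$. Fix also a function $\chi\approx\jp x^{-3n}$ with $|\p^\alpha\chi|\lesssim\chi$ and spectrum in $|\xi|\le1/8$; it is obtained by convolving $\jp x^{-3n}$ with a suitable nonnegative Schwartz function. For $Q\in\cQ_\mu$ with center $x_Q$ let $\chi_Q=\chi((x-x_Q)/\mu)$.

We use the semiclassical Weyl quantization $\sigma^w=\sigma^w(x,hD)$, $0<h\le1$. For an order function $m(x,\eta)$, $S(m)$ is the class of symbols all of whose derivatives are $O(m)$. The following facts can be found in \cite[Chapters 4 and 13]{Z}. The errors depend on finitely many seminorms.
\begin{itemize}
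\item[(S1)] If $\sigma_j\in S(m_j)$, then $\sigma_1^w\sigma_2^w=(\sigma_1\sigma_2+hr)^w$ with $r$ bounded in $S(m_1m_2)$. Also $\frac ih[\sigma_1^w,\sigma_2^w]=(\{\sigma_1,\sigma_2\}+hr)^w$. Here $r=0$ if $\sigma_1$ is a quadratic polynomial. In general $r$ is bounded in $S(m)$ if, for each of the pairs $(\p_\eta^2\sigma_1,\p_x^2\sigma_2)$, $(\p_x\p_\eta\sigma_1,\p_x\p_\eta\sigma_2)$, $(\p_x^2\sigma_1,\p_\eta^2\sigma_2)$, the two entries lie in classes whose order functions have product $O(m)$.
\item[(S2)] If $\sigma\in S(1)$, then $\|\sigma^w\|_{L^2\to L^2}\le\sup|\sigma|+O(h^{1/2})$.
\end{itemize}
Let $m\ge1$, and let $g\in S(m^{1/2})$ satisfy $g\gtrsim m^{1/2}$. For small $h$, the operator $g^w$ has the inverse $(1/g)^w(1+O_{L^2}(h))$. Conjugating by it and using (S1) and (S2), we find for $\sigma\in S(m)$
\begin{equation}\label{gard}
|\jp{\sigma^wv_1,v_2}|\le\big(\sup|\sigma|/g^2+O(h^{1/2})\big)\|g^wv_1\|\,\|g^wv_2\|.
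\end{equation}

\subsection{Weights}

A weight is a Borel function $w(x)\ge0$.

\begin{definition}
The size of a weight $w$ is
\[
[w]=\inf\Big\{\sum_\mu\|w^\mu\|_{\cT_\mu\cM^1}\,:\,w\le\sum_\mu w^\mu\Big\}.
\]
\end{definition}

This quantity is monotone and countably subadditive, and translations change it by at most a fixed factor. Minkowski's inequality gives $[g*w]\lesssim\|g\|_{L^1}[w]$. If $w(x)\approx w(y)$ for $|x-y|\le1$, then $[w]\lesssim\sup_L\int_Lw$. In particular $[\jp x^{-\kappa}]<\infty$. Put
\[
\varrho_\lambda=\lambda^n\jp{\lambda x}^{-8n},\qquad w_{(\lambda)}=1+\lambda\,\varrho_\lambda*w.
\]
Then $w_{(2\lambda)}\approx w_{(\lambda)}$ and $w_{(\lambda)}(x+y)\lesssim\jp{\lambda y}^{8n}w_{(\lambda)}(x)$. Hence convolution with $\omega_\lambda$ is bounded on $L^2(w_{(\lambda)}^{\pm1}dx)$, with an absolute constant. If $v$ has spectrum in $|\xi|\lesssim\lambda$, then $\lambda\|w^{1/2}v\|^2\lesssim\|w_{(\lambda)}^{1/2}v\|^2$.

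\begin{lemma}\label{curves}
(i) $\varrho_\lambda*w\lesssim\lambda[w]$.

(ii) If a curve $X(\tau)$ stays at a bounded distance from a line and $|X_j'|\gtrsim1$ for some fixed $j$, then $\int w(X(\tau))d\tau\lesssim[w]$.
\end{lemma}

\Proof{Lemma \ref{curves}}
We may assume $\|w\|_{\cT_\mu\cM^1}\le1$. Integrating first in $x'$, we see that a cube $Q\in\cQ_\mu$ contributes $O(\lambda\jp{\operatorname{dist}(x,Q)/\mu}^{-2n})$ to $\varrho_\lambda*w(x)$. This gives (i). In (ii), a cube contributes $O(\|1_Qw\|_{\cM^1})$, and every cube met by the curve is met by one of a bounded number of parallel lines.
\done

\begin{definition}
Let $M\ge1$ and $\Lambda=(\Lambda_\alpha)$. A smooth weight $W\ge\jp x^{-\kappa}$ is regular, with constants $M,\Lambda$, if
\[
[W]\le M,\qquad|\p^\alpha W|\le\Lambda_\alpha W,\qquad W(x+y)\le\Lambda_0\jp y^{6n}W(x).
\]
The operator $Bu=\vec b_1\cdot\nabla u+\vec b_2\cdot\nabla\bar u+c_1u+c_2\bar u$ is subordinate to $W$ if
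\[
|\vec b_1|+|\vec b_2|\le W,\qquad|\p^\alpha\vec b_j|\le\Lambda_\alpha W,\qquad|\p^\alpha c_j|\le\Lambda_\alpha.
\]
\end{definition}

The following convention is essential. \emph{The constants $C$, and those implicit in $\lesssim$ and $\approx$, may depend on $n,s,A,P$ and $M$, but never on $\Lambda$. Constants which may depend on $\Lambda$ are written $C_\Lambda$.}

A regular weight is bounded and Lipschitz, by Lemma \ref{curves}(i). Therefore
\begin{equation}\label{Wl}
W_{(\lambda)}=\|\varrho_1\|_{L^1}\lambda W+O(C_\Lambda).
\end{equation}
Since also $\|[S_\lambda,W^{1/2}]\|_{L^2\to L^2}\le C_\Lambda/\lambda$, we have
\begin{equation}\label{LP}
\sum_\lambda\|W_{(\lambda)}^{1/2}z_\lambda\|^2\le C\|J^{1/2}(W^{1/2}z)\|^2+C_\Lambda\|z\|^2.
\end{equation}

\subsection{Function Spaces and Commutators}

For a weight $w$ define
\[
\|u\|^2_{\cX^s_w}=\sum_\lambda\lambda^{2s}\|w_{(\lambda)}^{1/2}u_\lambda\|_2^2,\qquad
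\|f\|^2_{\cY^s_w}=\sum_\lambda\lambda^{2s}\|w_{(\lambda)}^{-1/2}f_\lambda\|_2^2.
\]
The spaces $\cX^s_w$ and $\cY^{-s}_w$ are dual to each other, and $J^s$ maps $\cX_w^s$ onto $\cX_w^0$ and $\cY_w^s$ onto $\cY_w^0$, all with constants independent of $w$. By Lemma \ref{curves}(i), $L^2H^s\subset\cY^s_w\subset L^2H^{s-1}$ when $[w]\le M$.

On the spaces (\ref{list}), and on $\ell^{2,\pm n}$, the shift by $k$ has norm $O(\jp k^n)$. Thus $1_Q$ may be replaced by $\chi_Q$ in the definition of $E_\lambda Z$ for the lattice norms $Z$ used below. If $Z$ is translation invariant up to a constant, convolution with $\omega_\nu$ is bounded on $E_\lambda Z$. The norms $E_\lambda L^2$ and $E_\nu L^2$ are comparable up to a fixed power of $\nu/\lambda$. For the spaces (\ref{list}), Cauchy--Schwarz and the inequality $\jp{x/\lambda}\le(\nu/\lambda)\jp{x/\nu}$ give more precisely
\begin{equation}\label{scale}
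\|g\|_{E_\lambda L^2}\lesssim(\nu/\lambda)^{n/2}\|g\|_{E_\nu L^2},\qquad\lambda\le\nu.
\end{equation}

Put
\[
u_\lambda^\sharp=\sum_{\lambda/4\le\nu\le4\lambda}\omega_\lambda*|u_\nu|,\qquad
u_\lambda^\flat=u_\lambda^\sharp+\sum_\nu(\lambda\nu)^{-N}\omega_1*|u_\nu|.
\]
If $B$ is subordinate to $W$, then
\begin{equation}\label{comm}
|[S_\lambda,\cL]u|\lesssim\lambda\jp x^{-\rho}u_\lambda^\sharp+u_\lambda^\flat,\qquad
|[S_\lambda,B]u|\le C_\Lambda u_\lambda^\flat,\qquad
|Bu_\lambda|\le C\lambda Wu_\lambda^\sharp+C_\Lambda u_\lambda^\flat.
\end{equation}
Indeed, the kernel of $[S_\lambda,a_{jk}]$ is $O(\lambda^{-1}\jp x^{-\rho}\omega_\lambda(x-y))$. When $\nu\notin[\lambda/4,4\lambda]$, only the frequencies $\gtrsim\max(\lambda,\nu)$ of the coefficients contribute to $S_\lambda\cL u_\nu$. The terms involving $B$ are treated in the same way.

\section{THE BICHARACTERISTIC FLOW}

\subsection{Asymptotics of the Flow}

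Let $H$ be the Hamilton field of $a$, let $\Phi_t=(X(t),\Xi(t))$ be its flow, and let $H_0=2A^0\xi\cdot\nabla_x$. Reversing time is the same as replacing $\xi$ by $-\xi$, so $-A$ also satisfies (H1) and (H2).

\begin{lemma}\label{flow}
Let $(X(0),\Xi(0))=(x,\xi)$ with $|\xi|=1$.

(i) The flow is global and $|\Xi(t)|\approx1$.

(ii) $\int_\R w(X(t))dt\lesssim[w]$ for every weight $w$.

(iii) For $R\ge1$, the set of $t$ with $|X(t)|\le R$ has diameter $O(R)$. For such $t$,
\[
|\p_x^\beta\p_\xi^\alpha\Phi_t(x,\xi)|\le C_{R,\alpha,\beta}\jp x^{|\alpha|}.
\]
\end{lemma}

\Proof{Lemma \ref{flow}}
Use the parameter $d\tau=|\Xi|dt$. The pair $(X,\Xi/|\Xi|)$ solves an autonomous system with bounded right hand side, so it exists for all $\tau$. Moreover,
\[
|X'|\approx1,\qquad|X''|+|(\log|\Xi|)'|\lesssim\jp X^{-\rho-1}.
\]
Hence $(|X|^2)''\gtrsim1$ for $|X|\ge R_0$, with $R_0$ large. By (H2) and compactness, a trajectory in $\{|x|\le R_0\}$ reaches $\{|x|=R_0+1\}$ within a bounded $\tau$-time, in either direction. From then on $|X|^2$ is convex and grows as we move away. Thus on every trajectory there is a point $\tau_*$ with
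\begin{equation}\label{escape}
\jp{X(\tau)}\approx\jp{X(\tau_*)}+|\tau-\tau_*|.
\end{equation}
It follows that $\int|(\log|\Xi|)'|d\tau\lesssim1$, which gives (i). Also $\int\jp{\tau-\tau_*}|X''|d\tau\lesssim1$. So the trajectory splits into boundedly many curves as in Lemma \ref{curves}(ii), which gives (ii).

The first part of (iii) follows from (\ref{escape}). Fix $t_1$ with $|X(t_1)|\le R$. Then $|t_1|\lesssim R+|x|$ and $\jp{X(t)}\ge c_R\jp{t-t_1}$. Put $e=A-A^0$ and $Y=X+2(t_1-t)A^0\Xi$. Then
\[
\dot Y=2e(X)\Xi+2(t_1-t)A^0\dot\Xi,\qquad\dot\Xi_j=-\p_je(X)\Xi\cdot\Xi,\qquad X=Y-2(t_1-t)A^0\Xi.
\]
In any derivative of the right hand sides with respect to $(Y,\Xi)$, each factor $t_1-t$ is accompanied by a derivative of $e$. By (H1), all these derivatives are $O_R(\jp{t-t_1}^{-\rho})$ along the trajectory, which is integrable. By Gronwall's inequality and induction, all derivatives of the map $(Y,\Xi)(0)\mapsto(Y,\Xi)(t_1)=\Phi_{t_1}$ are bounded. Since $(Y,\Xi)(0)=(x+2t_1A^0\xi,\xi)$, this proves (iii).
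\done

\subsection{The Integrating Factor}

From now on the fiber variable is called $\eta$, and parity refers to $\eta$. Given a regular weight $W$, let
\[
m=1+W(x)\jp\eta.
\]

\begin{lemma}\label{factor}
Let $\gamma(x,\eta)$ be real, homogeneous of degree one in $\eta$, and either even or odd. Assume $|\gamma|\lesssim W|\eta|$ and $|\p_x^\beta\p_\eta^\alpha\gamma|\le C_{\Lambda,\alpha,\beta}W|\eta|^{1-|\alpha|}$. For every $\epsilon>0$ there is a real symbol $p$ of the opposite parity such that
\[
|p|\le C,\qquad|Hp-\gamma|\le\epsilon W\jp\eta+C_{\Lambda,\epsilon},
\]
with $C$ independent of $\epsilon$ and $\Lambda$. Moreover $p\in S(1)$, $\nabla_\eta p\in S(\jp x/\jp\eta)$ and $Hp\in S(m)$, with seminorms depending only on $M,\Lambda,\epsilon$.
\end{lemma}

\Proof{Lemma \ref{factor}}
For $R\ge1$ write $\gamma=\gamma_1+\gamma_2$ with $\gamma_1=\theta(x/R)\gamma$. Let $t_*=x\cdot A^0\eta/(2|A^0\eta|^2)$ and
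\begin{align*}
p_1&=\tfrac12\int_\R\sgn(t)\,\gamma_1(\Phi_{-t}(x,\eta))\,dt,\\
p_2&=\int_0^{t_*}\gamma_2(x-2tA^0\eta,\eta)\,dt,\\
p_3&=\tfrac12\int_\R\sgn(t)\,\theta(t)\,\gamma(x-2tA^0\eta,\eta)\,dt.
\end{align*}
All three have the parity opposite to that of $\gamma$. They are bounded by $C$, by Lemmas \ref{flow}(ii) and \ref{curves}(ii). Since $H_0t_*=1$, we have
\[
Hp_1=\gamma_1,\qquad H_0p_2=\gamma_2,\qquad H_0p_3=\gamma+\tfrac12\int_\R\sgn(t)\theta'(t)\gamma(x-2tA^0\eta,\eta)dt.
\]
On $|\eta|\ge1$, both $p_3$ and the last integral belong to $S(1)$. The functions $p_1,p_2$ are homogeneous of degree zero and satisfy
\begin{equation}\label{cks}
|\p_x^\beta\p_\eta^\alpha p_j|\le C_{\Lambda,R,\alpha,\beta}(\jp x/|\eta|)^{|\alpha|},\qquad j=1,2.
\end{equation}
For $p_1$ this is Lemma \ref{flow}(iii). For $p_2$ it follows by differentiation, since $|t_*|\lesssim|x|/|\eta|$; in this case the constants do not depend on $R$.

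The point $x-2t_*A^0\eta$ is the point of its line closest to the origin. Hence $p_2=0$ for $|x|\le R$, and
\[
|(H-H_0)p_2|\le C_\Lambda1_{|x|\ge R}\jp x^{-\rho}|\eta|\le C_\Lambda R^{\kappa-\rho}W|\eta|.
\]
Choose $R$ so that this is at most $\epsilon W|\eta|$, and set
\[
p=(1-\theta(\eta))\Big[\theta(x/|\eta|)(p_1+p_2)+(1-\theta(x/|\eta|))p_3\Big].
\]
The bounds (\ref{cks}) are used only where $|x|\le2|\eta|$, so $p$ and $\nabla_\eta p$ lie in the stated classes. In that region $(H-H_0)p_2\in S(\jp x^{-\rho}\jp\eta)\subset S(m)$. By (H1), $(H-H_0)p_3\in S(1)$ on $|x|\ge|\eta|\ge1$. The terms in which $H$ falls on a cutoff are also in $S(1)$.
\done

\section{LINEAR ULTRAHYPERBOLIC EQUATIONS}

Let $W$ be a regular weight and let $B$ be subordinate to it. Put $\cP_0=\p_t-i\cL$ and $\cP=\cP_0-B$. We study
\begin{equation}\label{lin}
\cP u=f,\qquad u(0)=u_0.
\end{equation}
After reversing time, the adjoint of $\cP$ with respect to $\re\jp{\cdot,\cdot}$ has the same form, with $-A$ in place of $A$. So every result for (\ref{lin}) applies to the backward adjoint problem as well. In this section $s\in\R$ is arbitrary, and $T_0>0$ denotes a time depending only on $n,s,A,M,\Lambda$.

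\subsection{Smoothing with Regular Weights}

\begin{proposition}\label{regular}
For $T\le T_0$, $u_0\in H^s$ and $f\in\cY^s_W$, the IVP (\ref{lin}) has a unique solution $u\in C([0,T];H^s)$, and
\[
\|u\|_{L^\infty H^s}+\|u\|_{\cX_W^s}\le C\big(\|u_0\|_{H^s}+\|f\|_{\cY^s_W}\big).
\]
\end{proposition}

\Proof{Proposition \ref{regular}}
First let $u$ be smooth, and put $v=J^su$. The principal symbol of $i[J^s,\cL]J^{-s}$ is $sH\log|\xi|$. Let
\[
\gamma=-\im\vec b_1\cdot\eta+sH\log|\eta|,\qquad\gamma^\circ=(1-\theta(\eta))\gamma.
\]
The symbol $\gamma$ is odd and satisfies the hypotheses of Lemma \ref{factor}. The classical calculus gives
\[
\p_tv=-ih^{-2}a^wv+h^{-1}(\gamma^\circ+i\re\vec b_1\cdot\eta)^wv+h^{-1}(i\vec b_2\cdot\eta)^w\bar v+\mathcal Rv+J^sf,
\]
where $\mathcal R$ is real linear and bounded on $L^2$ by $C_{\Lambda,h}$.

Apply Lemma \ref{factor} to $\gamma$ and to $W|\eta|$. This yields an even symbol $p$ and an odd symbol $q$, both bounded by a constant $C_0$ independent of $\epsilon$ and $\Lambda$. Define
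\[
k=e^{-2p}\big(2\cosh(5C_0)-\sinh(5q)\big),\qquad G=e^{-2p}\cosh(5q)\,W\jp\eta.
\]
Then $k\approx1$, $G\approx W\jp\eta$, and $G$ is even. We have
\[
Hk+2\gamma^\circ k=-5e^{-2p}\cosh(5q)Hq+2(\gamma^\circ-Hp)k.
\]
Fixing $\epsilon$ small, depending on $C_0$, we obtain
\begin{equation}\label{sym}
|Hk+2\gamma^\circ k+5G|\le G+C_\Lambda=:g^2.
\end{equation}
Here we take $C_\Lambda\ge1$, so that $g$ is even and (\ref{gard}) applies.

We claim that $\frac ih[a^w,k^w]=(Hk+hr)^w$ with $r$ bounded in $S(m)$. The part $A^0\eta\cdot\eta$ of $a$ leaves no remainder. For the part $(A-A^0)\eta\cdot\eta$ we use (S1), (H1) and $\nabla_\eta k\in S(\jp x/\jp\eta)$, which give $r\in S(\jp x^{-\rho}\jp\eta)\subset S(m)$. Therefore, by (S1) and (\ref{gard}),
\begin{align*}
h\frac d{dt}\jp{k^wv,v}\le{}&\jp{(Hk+2\gamma^\circ k)^wv,v}+2\re\jp{(ik\,\vec b_2\cdot\eta)^w\bar v,v}\\
&+C_\Lambda h\|g^wv\|^2+C_{\Lambda,h}\|v\|^2+2h|\jp{J^sf,k^wv}|.
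\end{align*}
By (\ref{sym}), the first term is at most $(-4+C_\Lambda h^{1/2})\|g^wv\|^2+C_\Lambda\|v\|^2$.

In the second term we use that the transpose of $\sigma^w$ has symbol $\sigma(x,-\eta)$. Thus $\jp{\sigma^w\bar v,v}=0$ for odd $\sigma$, and $k$ may be replaced by its odd part $-e^{-2p}\sinh(5q)$. The resulting symbol is bounded by $G$. Since $g$ is real and even, $\|g^w\bar v\|=\|g^wv\|$. So the second term is at most $(2+C_\Lambda h^{1/2})\|g^wv\|^2$. For $h$ small, depending on $M$ and $\Lambda$, we conclude that
\[
\frac d{dt}\jp{k^wv,v}+h^{-1}\|g^wv\|^2\le C_\Lambda\|v\|^2+2|\jp{J^sf,k^wv}|.
\]

For small $h$ we also have $\jp{k^wv,v}\approx\|v\|^2$. Since $\jp\xi\le h^{-1}\jp{h\xi}$ and $(1+k^2)W\jp\eta\lesssim g^2$, the bounds (\ref{LP}), (S1) and (\ref{gard}) give
\[
\sum_\lambda\|W_{(\lambda)}^{1/2}z_\lambda\|^2\le Ch^{-1}\|g^wv\|^2+C_\Lambda\|v\|^2\qquad\text{for }z=v\text{ and }z=k^wv.
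\]
Now fix $h$, integrate in time, and bound the last pairing by $C\|f\|_{\cY_W^s}\|k^wv\|_{\cX^0_W}$. The estimate follows when $C_\Lambda T$ is small.

Applied at the level $s-2$, the estimate gives uniqueness. Applied to the adjoint problem, it gives existence by the Hahn--Banach theorem, exactly as in \cite[Section 2.3]{KPRV}. Smooth data have smooth solutions, and the general case follows by density.
\done

\subsection{Smoothing with Rough Weights}

\begin{lemma}\label{slab}
Let $v\in H^1([0,T];L^2)$ have spectrum in $\lambda/4\le|\xi|\le4\lambda$. For every weight $w$,
\[
\lambda\|w^{1/2}v\|_2^2\lesssim\|w\|_{\cM^1}\,\mathcal E(v),
\]
where
\[
\mathcal E(v)=\|v(0)\|^2+\|v(T)\|^2+\lambda\|\jp x^{-\rho/2}v\|_2^2+\iint|\cP_0v|\;(\omega_\lambda*|v|)\,dxdt.
\]
\end{lemma}

\Proof{Lemma \ref{slab}}
Let $\epsilon>0$ be small. By finite partitions of unity, $v$ is a sum of $C_\epsilon$ functions $z=\zeta(x)\psi(D/\lambda)v$. Here $\psi$ is supported in a ball $B(\eta,\epsilon)$ with $|\eta|\approx1$, $\nabla\zeta$ has compact support, and $A$ varies by at most $\epsilon$ on the support of $\zeta$. There is an index $j$ such that $(A(x)\eta)_j$ has constant sign and modulus $\gtrsim1$ on that support. It suffices to prove
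\[
\lambda Z^2\lesssim\mathcal E(v),\qquad Z=\|z\|_{L^\infty_{x_j}L^2_{t,x'}}.
\]
Note that $Z<\infty$, and that $\omega_\lambda*$ maps $L^2_{t,x}$ to $L^\infty_{x_j}L^2_{t,x'}$ with norm $O(\lambda^{1/2})$.

On functions with spectrum in $B(\lambda\eta,\epsilon\lambda)$, the operator $\nabla-i\lambda\eta$ is convolution with a kernel of $L^1$ norm $O(\epsilon\lambda)$. Commuting $\zeta$ with this convolution gives
\[
\|(\nabla-i\lambda\eta)z\|_{L^\infty_{x_j}L^2_{t,x'}}\le C\epsilon\lambda Z+C_\epsilon\lambda^{1/2}\|\jp x^{-\rho}v\|_2.
\]
As in (\ref{comm}), $|\cP_0z|\le C_\epsilon(\omega_\lambda*|\cP_0v|+\lambda\jp x^{-\rho}\omega_\lambda*|v|)$. Now integrate in time the identity
\[
\frac d{dt}\int_{x_j<r}|z|^2=-2\int_{x_j=r}\im\big(\bar z\,(A\nabla z)_j\big)+2\re\int_{x_j<r}\bar z\,\cP_0z,
\]
write $\nabla z=i\lambda\eta z+(\nabla-i\lambda\eta)z$, and take the supremum over $r$. We get
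\[
\lambda Z^2\le C\epsilon\lambda Z^2+C_\epsilon\lambda^{1/2}Z\|\jp x^{-\rho}v\|_2+C_\epsilon\mathcal E(v).
\]
The lemma follows by fixing $\epsilon$ small.
\done

\begin{lemma}\label{upgrade}
If $[w]\le1$, there is a regular weight $\widetilde W$, with absolute constants, such that for every $\lambda$ and every smooth $u$
\[
\|w_{(\lambda)}^{1/2}u_\lambda\|_2^2\lesssim\|u_\lambda(0)\|^2+\|u_\lambda(T)\|^2+\|\widetilde W_{(\lambda)}^{1/2}u_\lambda\|_2^2+\iint|\cP_0u_\lambda|\;(\omega_\lambda*|u_\lambda|)\,dxdt.
\]
\end{lemma}

\Proof{Lemma \ref{upgrade}}
Let $w\le\sum w^\mu$ with $\sum\|w^\mu\|_{\cT_\mu\cM^1}\le2$. For $Q\in\cQ_\mu$ put $c_Q=\|1_Qw^\mu\|_{\cM^1}$, and define
\[
\widetilde W=\jp x^{-\kappa}+\sum_\mu\sum_{Q\in\cQ_\mu}\mu^{-1}c_Q\chi_Q^2.
\]
The integrals of $\widetilde W$ over lines are bounded, so it is regular with absolute constants. Also $\sum_\mu\sum_Qc_Q\chi_Q^2\lesssim1$.

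The case $\lambda=1$ follows from Lemma \ref{curves}(i). Let $\lambda\ge2$ and $v=u_\lambda$. The weight
\[
w_Q=\chi_Q^{-2}\,\varrho_\lambda*(1_Qw^\mu)\lesssim(\jp\cdot^{6n}\varrho_\lambda)*(1_Qw^\mu)
\]
has $\|w_Q\|_{\cM^1}\lesssim c_Q$. Apply Lemma \ref{slab} to $w_Q$ and $\chi_Qv$. Since
\[
|\cP_0(\chi_Qv)|\lesssim\chi_Q\big(|\cP_0v|+\lambda\mu^{-1}\omega_\lambda*|v|\big),\qquad\omega_\lambda*|\chi_Qv|\lesssim\chi_Q\,\omega_\lambda*|v|,
\]
summation over $Q$ and $\mu$ gives the result.
\done

\begin{theorem}\label{rough}
Let $T\le T_0$ and let $w$ be any weight with $[w]\le M$. For $u_0\in H^s$ and $f\in\cY^s_w$, the IVP (\ref{lin}) has a unique solution $u\in C([0,T];H^s)$, and
\[
\|u\|_{L^\infty H^s}+\|u\|_{\cX_w^s}\le C\big(\|u_0\|_{H^s}+\|f\|_{\cY^s_w}\big).
\]
\end{theorem}

\Proof{Theorem \ref{rough}}
We may assume that $[w]\le1$ and, by density, that $u_0$ and $f$ are smooth. Replace $W$ by $W+\widetilde W$. By (\ref{comm}) and (\ref{Wl}),
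\[
|\cP_0u_\lambda|\le|f_\lambda|+CW_{(\lambda)}u_\lambda^\sharp+C_\Lambda u_\lambda^\flat.
\]
Multiply the inequality of Lemma \ref{upgrade} by $\lambda^{2s}$ and sum. For $C_\Lambda T\le1$ and any weight $w'$ we obtain
\begin{equation}\label{star}
\|u\|^2_{\cX_w^s}\lesssim\|u\|^2_{L^\infty H^s}+\|u\|^2_{\cX_W^s}+\|f\|_{\cY^s_{w'}}\|u\|_{\cX^s_{w'}}.
\end{equation}
Taking $w'=W$ and using Proposition \ref{regular} gives
\[
\|u\|_{L^\infty H^s}+\|u\|_{\cX_w^s}\lesssim\|u_0\|_{H^s}+\|f\|_{\cY_W^s}.
\]
Apply this, with $-s$ in place of $s$, to the solution $z$ of $\cP^*z=g$ on $[0,t_0]$ with $z(t_0)$ prescribed. The identity
\begin{equation}\label{dual}
\re\Big(\jp{u(t_0),z(t_0)}+\int_0^{t_0}\jp{u,g}\,dt\Big)=\re\Big(\jp{u_0,z(0)}+\int_0^{t_0}\jp{f,z}\,dt\Big)
\end{equation}
then yields
\[
\|u\|_{L^\infty H^s}+\|u\|_{\cX_W^s}\lesssim\|u_0\|_{H^s}+\|f\|_{\cY_w^s}.
\]
Insert this in (\ref{star}) with $w'=w$.
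\done

When $B=0$ we may take $W=\jp x^{-\kappa}$, and by iteration Theorem \ref{rough} holds with $T=1$. In particular $e^{it\cL}$ is bounded on each $H^s$ for $|t|\le1$, and it is unitary on $L^2$.

\subsection{The Maximal Function}

We use the standard short time parametrix \cite[Section 10.2]{Z}. Let the real symbols $p,\zeta$ range over a bounded subset of $C_0^\infty(\R^{2n})$. For $|\tau|\le\tau_0$, with $\tau_0$ small, the kernel of $\zeta^we^{-i\tau p^w/h}\zeta^w$ is
\begin{equation}\label{wkb}
h^{-n}\int e^{i(\varphi(\tau,y,\eta)-y'\cdot\eta)/h}\sigma(\tau,y,y',\eta;h)\,d\eta+O(h^\infty).
\end{equation}
Here $\varphi=y\cdot\eta-\tau p(y,\eta)+O(\tau^2)$ in $C^\infty$. The amplitude $\sigma$ is bounded in $C^\infty$, and $(y,\eta)$ stays in a small neighborhood of the support of $\zeta$.

\begin{proposition}\label{maximal}
Let $\delta>0$, $[w]\le M$ and $Q\in\cQ_\lambda$. Then
\[
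\|1_Qu_\lambda\|_{\cM^2}\le C_\delta\,\lambda^{\frac{n-1}2+\delta}\big(\|u(0)\|+\|\cP_0u\|_{\cY^0_w}\big).
\]
\end{proposition}

\Proof{Proposition \ref{maximal}}
For bounded $\lambda$ this is Bernstein's inequality, so let $\lambda$ be large.

\underline{Step 1}. Let $u=e^{it\cL}u_0$, $0\le t\le1$, with $\|u_0\|=1$. Cover $Q$ by $O(\log\lambda)$ balls $B(x_0,R/2)$ such that $1\le R\lesssim\lambda$, and either $R=1$ or $|x_0|\ge8R$. Fix one of them and put $z=\theta((x-x_0)/R)u_\lambda$. Theorem \ref{rough}, with the weight $R^{-1}\jp{(x-x_0)/R}^{-2}$, shows that $u_\lambda^\sharp$ has norm $O((R/\lambda)^{1/2})$ in $L^2([0,1]\times B(x_0,2R))$. On this ball $\jp x^{-\rho}\lesssim R^{-1}$. Hence (\ref{comm}) gives
\begin{equation}\label{quasi}
\|z\|_2+(R/\lambda)\|\cP_0z\|_2\lesssim(R/\lambda)^{1/2}.
\end{equation}

Rescale by $y=(x-x_0)/R$ and $\tau=\lambda t/R$, and let $h=(R\lambda)^{-1}$. By (H1), the symbols
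\[
p=\theta(y/3)\theta(\eta/8)\,A(x_0+Ry)\eta\cdot\eta,\qquad\zeta=\theta(y)\theta(\eta/3)
\]
stay in a bounded subset of $C_0^\infty$. Up to $O(h^\infty)$, $z$ is localized in $|y|\le2$, $|\eta|\le2$, and $z=\zeta^wz$ for $|y|\le1/2$. So (\ref{quasi}) becomes
\begin{equation}\label{quasi2}
\|z\|_{L^2_{\tau,y}}+\|(\p_\tau+ip^w/h)z\|_{L^2_{\tau,y}}\lesssim R^{-n/2}.
\end{equation}

On the support of the amplitude in (\ref{wkb}), the Hessian of the phase in $\eta$ is $-2\tau A(x_0+Ry)+O(\tau^2)$. If $|y-y'|\le C|\tau|$, stationary phase bounds the kernel by $Ch^{-n}\jp{\tau/h}^{-n/2}$. Otherwise we integrate by parts. In both cases, for $|y|,|y'|\le1/2$, the kernel is
\[
O\big(h^{-n}\jp{(y_j-y_j')/h}^{-n/2}\big).
\]
Since $n\ge2$, the integral of this bound in $y_j$ is $O(h^{1-n}|\log h|)$. By Young's inequality and the $TT^*$ argument, the map $g\mapsto1_{|y|\le1/2}\zeta^we^{-i\tau p^w/h}g$, $|\tau|\le\tau_0/2$, is bounded from $L^2$ to $\cM^2$ with norm $O(h^{(1-n)/2}|\log h|^{1/2})$.

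Divide the $\tau$-interval, whose length is $\gtrsim1$, into intervals $I$ of length comparable to $1$ and at most $\tau_0/2$. On each $I$ use Duhamel's formula and Minkowski's inequality, and average over the initial time in $I$. Summing squares over $I$ and using (\ref{quasi2}), we get
\[
\|1_{|y|\le1/2}z\|_{\cM^2}\lesssim h^{(1-n)/2}|\log h|^{1/2}R^{-n/2}.
\]
Returning to the variable $x$ multiplies this by $R^{1/2}$. Summing over the balls,
\begin{equation}\label{hom}
\|1_QS_\lambda e^{it\cL}u_0\|_{\cM^2}\lesssim\lambda^{(n-1)/2}(\log\lambda)^{3/2}\|u_0\|.
\end{equation}

\underline{Step 2}. Let $u(0)=0$ and $f=\cP_0u$. We use the dyadic argument of Rademacher and Menshov. For an interval $I$ put $g_I=\int_Ie^{-it\cL}f\,dt$. By Theorem \ref{rough} and duality, $\|g_I\|\lesssim\|1_If\|_{\cY_w^0}$. Hence $\sum_I\|g_I\|^2\lesssim\|f\|^2_{\cY^0_w}$ for disjoint intervals.

Now $u_\lambda(t)=S_\lambda e^{it\cL}g_{[0,t]}$. The interval $[0,t]$ is the union of at most one dyadic interval of each length $2^{-l}\ge\lambda^{-4}$, and of a remainder of length at most $\lambda^{-4}$. The contribution of a given $l$ is bounded pointwise by
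\[
\Big(\sum_{|I|=2^{-l}}\sup_t|S_\lambda e^{it\cL}g_I|^2\Big)^{1/2},
\]
to which (\ref{hom}) applies. There are $O(\log\lambda)$ values of $l$. By Bernstein's inequality the remainder is $O(\lambda^{n/2-1}\|f\|_{L^2H^{-1}})$ pointwise. Its $\cM^2$ norm on $Q$ is therefore $O(\lambda^{(n-1)/2}\|f\|_{\cY^0_w})$.
\done

\subsection{Linear Solutions and Decay}

Fix $\delta>0$, on which the constants may now depend. Define
\[
\|v\|_{X_\lambda}=\|v\|_{L^\infty L^2}+\lambda^{1/2}\sup_{[w]\le1}\|w^{1/2}v\|_2+\lambda^{-\frac{n-1}2-\delta}\|v\|_{\cM^2}+\lambda^{-2}\|\p_tv\|_2,
\]
\[
\|u\|^2_{X^s}=\sum_\lambda\lambda^{2s}\|u_\lambda\|^2_{E_\lambda X_\lambda},\qquad
\|f\|^2_{Y^s_w}=\sum_\lambda\lambda^{2s}\|w_{(\lambda)}^{-1/2}f_\lambda\|^2_{E_\lambda L^2_{t,x}}.
\]
The space $X^s$ is a Banach space contained in $C([0,T];E^s)$.

\begin{theorem}\label{local}
Let $E$ be one of the spaces (\ref{list}), $T\le T_0$ and $[w]\le1$. For $u_0\in E^s$ and $f\in Y_w^s$, the IVP (\ref{lin}) has a unique solution in $X^s$, and
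\[
\|u\|_{X^s}\le C\big(\|u_0\|_{E^s}+\|f\|_{Y^s_w}\big).
\]
\end{theorem}

\Proof{Theorem \ref{local}}
Adding $\jp x^{-\kappa}$ to $w$, we may assume $\lambda\jp x^{-\rho}\lesssim w_{(\lambda)}$ and $[w]\lesssim1$.

\underline{Step 1}. Let $v$ have spectrum in $\lambda/4\le|\xi|\le4\lambda$, or in $|\xi|\le4$ if $\lambda=1$. We claim that, for $Q\in\cQ_\lambda$,
\begin{equation}\label{one}
\|1_Qv\|_{X_\lambda}\lesssim D:=\|v(0)\|+\|w_{(\lambda)}^{-1/2}\cP v\|_2+C_\Lambda\|v\|_2.
\end{equation}
The dyadic pieces of $\cP v$ at frequencies far from $\lambda$ are commutators, so (\ref{comm}) gives $\|\cP v\|_{\cY_w^0}\lesssim D$. Theorem \ref{rough}, with the weights $w+W+w'$, $[w']\le1$, bounds the first two terms of the $X_\lambda$ norm. It also gives $\|v\|_{\cX_W^0}\lesssim D$. By (\ref{comm}) and (\ref{Wl}) we then have $\|\cP_0v\|_{\cY^0_{w+W}}\lesssim D$, and Proposition \ref{maximal} bounds the third term. The fourth is bounded using the equation and $w_{(\lambda)}\lesssim\lambda^2$.

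\underline{Step 2}. Let $F=\ell^2$ or $F=\ell^{2,-n}$, and let $E\subset F$ be either one of the spaces (\ref{list}) or $\ell^{2,n}$. Suppose that $u$ solves (\ref{lin}) and
\begin{equation}\label{glob}
\sum_\lambda\lambda^{2s}\|w_{(\lambda)}^{1/2}u_\lambda\|^2_{F_\lambda L^2_{t,x}}\lesssim\|u_0\|^2_{E^s}+\|f\|^2_{Y^s_w}.
\end{equation}
We show that the estimate of the theorem follows. Apply (\ref{one}) to $\chi_Qu_\lambda$ for each $Q\in\cQ_\lambda$. Since $\lambda\jp x^{-\rho}\le1$ for $|x|\ge\lambda$, (\ref{comm}) gives
\[
|\cP(\chi_Qu_\lambda)|\lesssim\chi_Q\big(|f_\lambda|+1_{|x|\le\lambda}\,w_{(\lambda)}u_\lambda^\sharp+C_\Lambda u_\lambda^\flat\big).
\]
The second term in the parentheses is supported in boundedly many cubes next to the origin, so it is controlled by (\ref{glob}). Take the $E$ norm in $Q$ and sum in $\lambda$. This gives
\begin{equation}\label{absorb}
\|u\|_{X^s}\le C\big(\|u_0\|_{E^s}+\|f\|_{Y_w^s}\big)+C_\Lambda\Big(\sum_\lambda\lambda^{2s}\|u_\lambda\|^2_{E_\lambda L^2_{t,x}}\Big)^{1/2}.
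\end{equation}
The last term is at most $C_\Lambda T^{1/2}\|u\|_{X^s}$, and it can be absorbed if it is finite.

To ensure finiteness, measure $u$ in (\ref{absorb}) with the norm
\[
\|c\|_{(j)}=\inf_{c'}\big(\|c'\|_E+j\|c-c'\|_F\big)
\]
in place of that of $E$. Shifts and changes of scale are dominated by positive linear operators which are bounded on both $E$ and $F$. So (\ref{absorb}) holds uniformly in $j$, and its last term is now finite by (\ref{glob}). Absorb it and let $j\to\infty$. By Fatou's lemma, $\|c\|_{(j)}$ increases to $\|c\|_E$.

\underline{Step 3}. For $F=\ell^2$, (\ref{glob}) is contained in Theorem \ref{rough}. Hence the theorem holds for $E=\ell^{2,n}$. Apply this case to the adjoint problem with index $-s$, and use (\ref{dual}). For smooth decaying data we obtain a bound for $u$ in $L^\infty F^s$ and for the left side of (\ref{glob}), with $F=\ell^{2,-n}$, in terms of the $F$ norms of $u_0$ and $f$. By density, solutions exist for all data for which these norms are finite. They are unique in $C([0,T];F^s)$, by (\ref{dual}) with smooth $z$. All the spaces (\ref{list}) are contained in $\ell^{2,-n}$, so Step 2 completes the proof.
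\done

\section{NONLINEAR EQUATIONS}

\subsection{Multilinear Estimates}

Let $E$ be one of the spaces (\ref{list}). We consider two cases:
\begin{itemize}
\item[(a)] $E\subset\cT$ and $s>n/2+1$. We put $r=1/2$.
\item[(b)] $E\subset\ell^2$, $P$ has no quadratic terms, and $s>s_d$. We put $r=1/2-1/(d-1)$.
\end{itemize}
In both cases $r\ge0$, and we define $\delta>0$ by $s=(n+1)/2+r+2\delta$. This fixes the space $X^s$.

We write $U=(u,\bar u,\nabla u,\nabla\bar u)$, with components $U^l$, and similarly $U'$, $V$, $U_0$ for $u'$, $v$, $u_0$. Set
\[
U^\star=\sum_\mu\sup_t|U_\mu|,\qquad\cN(U)=\sum_\mu\mu^r\|U_\mu\|_{E_\mu\cM^2}.
\]
The definition of $X^s$ and Bernstein's inequality give
\begin{equation}\label{N1}
\mu^r\|U_\mu\|_{E_\mu\cM^2}\lesssim\mu^{-\delta}\|u\|_{X^s},\qquad
\mu^r\|U_{0,\mu}\|_{E_\mu\cM^2}\lesssim\mu^{-\delta}\|u_0\|_{E^s}.
\end{equation}
For $U_\mu-U_\mu(0)=\int_0^t\p_tU_\mu$, Bernstein's inequality and the last term of the $X_\mu$ norm improve the first bound by the factor $\min(1,T^{1/2}\mu^2)$. Thus, for some $\delta'\in(0,1/2)$,
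\begin{equation}\label{N2}
\cN(U-U(0))\lesssim T^{\delta'}\|u\|_{X^s}.
\end{equation}

\begin{lemma}\label{coeff}
Let $1\le q\le d-1$, with $q\ge2$ in case (b). If $g_i$ has spectrum in $|\xi|\le2\mu_i$, then
\[
\Big[\prod_{i=1}^q\sup_t|g_i|\Big]\lesssim\prod_{i=1}^q\mu_i^r\|g_i\|_{E_{\mu_i}\cM^2}.
\]
Consequently, the size of a product of $q$ weights of the form $U^\star$ is bounded by a constant times the product of the corresponding $\cN(U)$.
\end{lemma}

\Proof{Lemma \ref{coeff}}
Assume $\mu_1\ge\dots\ge\mu_q$. Bernstein's inequality gives $\|g_i\|_{L^\infty}\lesssim\mu_i^{1/2}\|g_i\|_{E_{\mu_i}\cM^2}$.

In case (a), Cauchy--Schwarz on each cube gives $\|g_1\|_{\cT_{\mu_1}\cM^1}\lesssim\mu_1^{1/2}\|g_1\|_{E_{\mu_1}\cM^2}$. We put the other factors in $L^\infty$.

In case (b),
\[
\|g_1g_2\|_{\cT_{\mu_1}\cM^1}\le\sum_{Q\in\cQ_{\mu_1}}\|1_Qg_1\|_{\cM^2}\|1_Qg_2\|_{\cM^2}\lesssim\|g_1\|_{E_{\mu_1}\cM^2}\|g_2\|_{E_{\mu_2}\cM^2},
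\]
because $\|1_Qg_2\|^2_{\cM^2}$ is at most the sum of the same quantities over the subcubes in $\cQ_{\mu_2}$. The other factors cost
\[
\prod_{i\ge3}\mu_i^{1/2}\le\prod_{i=1}^q\mu_i^{\frac12-\frac1q}\le\prod_{i=1}^q\mu_i^r.
\]
\done

\begin{lemma}\label{para}
Let $\beta$ be a weight with $0<[\beta]<\infty$, and let $w=\beta/[\beta]$. Suppose that $m_\nu(x,t)$ has spectrum in $|\xi|\lesssim\nu$ and $|m_\nu|\le\beta$. Then
\[
\Big\|\sum_\nu m_\nu V^l_\nu\Big\|_{Y^s_w}\lesssim[\beta]\,\|v\|_{X^s}.
\]
\end{lemma}

\Proof{Lemma \ref{para}}
Only the terms with $\nu\gtrsim\lambda$ contribute at frequency $\lambda$. By Cauchy--Schwarz,
\[
w_{(\lambda)}^{-1/2}|S_\lambda(m_\nu V_\nu^l)|\lesssim[\beta]\,\lambda^{-1/2}\big(\omega_\lambda*(w|V_\nu|^2)\big)^{1/2}.
\]
By (\ref{scale}), the norm of the right side in $E_\lambda L^2_{t,x}$ is at most
\[
C[\beta]\,\lambda^{-1/2}(\nu/\lambda)^{n/2}\|w^{1/2}V_\nu\|_{E_\nu L^2_{t,x}}\lesssim[\beta]\,(\nu/\lambda)^{(n+1)/2}\|v_\nu\|_{E_\nu X_\nu}.
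\]
Since $s>(n+1)/2$, Schur's test concludes the proof.
\done

\subsection{The Nonlinear Cauchy Problem}

\begin{theorem}\label{main}
Let $n\ge2$, assume (H1)--(H3), and let $E$ be one of the spaces (\ref{list}). Suppose that either
\begin{itemize}
\item[(a)] $s>n/2+1$ and $E\subset\cT$, or
\item[(b)] $P$ has no quadratic terms, $s>n/2+1-1/(d-1)$ and $E\subset\ell^2$.
\end{itemize}
Then for every $K>0$ there is $T>0$ such that, whenever $\|u_0\|_{E^s}\le K$, the IVP (\ref{ivp}) has a unique solution
\[
u\in X^s\subset C([0,T];E^s).
\]
Moreover $\|u\|_{X^s}\le C(K)$, and the map $u_0\mapsto u$ is locally Lipschitz from $E^s$ to $X^s$. If $\vec b_2=0$, $c_2=0$ and $P$ does not involve $\bar u$ or $\nabla\bar u$, this map is holomorphic.
\end{theorem}

\Proof{Theorem \ref{main}}
\underline{Step 1}. For a large $\mu_0$, to be chosen, let
\[
U^0=\sum_{\mu\le\mu_0}U_{0,\mu},\qquad\beta_l=\p_lP(U^0).
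\]
Let $B$ be the sum of the lower order linear terms in (\ref{ivp}) and $\sum_l\beta_lU^l$. Then (\ref{ivp}) reads
\[
\cP u=N(u):=P(U)-\sum_l\beta_lU^l.
\]
By (\ref{N1}) and Lemma \ref{coeff}, $[\,|\beta_l|\,]\le C(K)$ uniformly in $\mu_0$. By (H3) we can choose $\epsilon_\alpha>0$ so that
\[
W_b=\chi^2*\sum_\alpha\epsilon_\alpha\big(|\p^\alpha\vec b_1|+|\p^\alpha\vec b_2|\big)
\]
has bounded integrals over lines. The embedding $W^{n,1}\subset L^\infty$ on unit balls gives $|\p^\alpha\vec b_j|\le C_\alpha W_b$. Put
\[
W=\jp x^{-\kappa}+C_1W_b+C_1\,\mu_0^n\chi^2(\mu_0\,\cdot)*\sum_l|\beta_l|,
\]
with $C_1$ large and independent of $\mu_0$. The $\beta_l$ have spectrum in $|\xi|\lesssim\mu_0$. So $W$ is regular and $B$ is subordinate to $W$, with
\[
M=M(K),\qquad\Lambda=\Lambda(K,\mu_0).
\]
Thus the constant in Theorem \ref{local} depends on $K$ but not on $\mu_0$. Call it $C_2$. Let $\mathcal Gf$ be the solution of $\cP u=f$ with zero data.

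\underline{Step 2}. Write $U_{<\nu}=\sum_{\mu<\nu}U_\mu$. Telescoping gives
\[
P(U)=\sum_{\nu,l}m_{l,\nu}(U)U^l_\nu,\qquad m_{l,\nu}(U)=\int_0^1\p_lP(U_{<\nu}+\tau U_\nu)\,d\tau.
\]
The series converges uniformly in case (a). In case (b) it converges in $L^1+L^2$, since $H^{s-1}\subset L^2\cap L^d$. Let $R\ge K$, $\|u\|_{X^s}\le R$, $\|u'\|_{X^s}\le R$, and $v=u-u'$. Then
\begin{equation}\label{diff}
N(u)-N(u')=\sum_{\nu,l}\big(m_{l,\nu}(U)-\beta_l\big)V_\nu^l+\sum_{\nu,l}\big(m_{l,\nu}(U)-m_{l,\nu}(U')\big)U'^{\,l}_\nu.
\end{equation}

Consider the first sum. For $\nu>\mu_0$ the coefficient has spectrum in $|\xi|\lesssim\nu$, and
\[
|U_{<\nu}+\tau U_\nu-U^0|\le(U-U_0)^\star+\sum_{\mu>\mu_0}|U_{0,\mu}|.
\]
By the mean value theorem, Lemma \ref{coeff}, (\ref{N1}) and (\ref{N2}), these coefficients are bounded by a single weight of size at most
\[
C(R)\big(\|u(0)-u_0\|_{E^s}+T^{\delta'}+\mu_0^{-\delta}\big).
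\]
The terms with $\nu\le\mu_0$ have bounded coefficients and spectrum in $|\xi|\lesssim\mu_0$. Since $w_{(\lambda)}\ge1$, their norm in any $Y_w^s$ is at most $C(R,\mu_0)T^{1/2}\|v\|_{X^s}$.

In the second sum the coefficients are bounded by a weight of size at most
\[
C(R)\,\cN(V)\le C(R)\big(\|v(0)\|_{E^s}+T^{\delta'}\|v\|_{X^s}\big).
\]
We apply Lemma \ref{para} and Theorem \ref{local} to each sum, with its own weight, and obtain
\begin{align}
\|\mathcal G(N(u)-N(u'))\|_{X^s}\le{}&C_2C(R)\big(\|u(0)-u_0\|_{E^s}+\mu_0^{-\delta}+C(R,\mu_0)T^{\delta'}\big)\|v\|_{X^s}\nonumber\\
&+C_2C(R)\|v(0)\|_{E^s}\|u'\|_{X^s}.\label{contr}
\end{align}

\underline{Step 3}. Let $R=(2C_2+1)(K+1)$. Choose first $\mu_0$ large, then $\epsilon\in(0,1)$ and $T\le T_0$ small, so that the coefficient of $\|v\|_{X^s}$ in (\ref{contr}) is at most $1/2$ whenever $\|u(0)-u_0\|_{E^s}\le\epsilon$. These choices depend on $u_0$ only through $K$.

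For $\|\tilde u_0-u_0\|_{E^s}\le\epsilon$, let $\Gamma u$ solve $\cP\Gamma u=N(u)$ with data $\tilde u_0$. By (\ref{contr}) with $u'=0$, $\Gamma$ maps the set
\[
\{u\,:\,\|u\|_{X^s}\le R,\ u(0)=\tilde u_0\}
\]
into itself. This set contains the solution of the homogeneous linear problem. By (\ref{contr}) with $v(0)=0$, $\Gamma$ is a contraction on it. This proves existence, and (\ref{contr}) also gives the Lipschitz dependence on $\tilde u_0$.

If two solutions in $X^s$ have the same data, choose $R$ larger than both norms. Then (\ref{contr}) shows that they agree for a short time, and we iterate. Finally, under the last hypothesis of the theorem, the iterates are holomorphic in $\tilde u_0$ and converge uniformly.
\done

\subsection{Optimality}

Let $A=A^0$ be constant, of any signature, and let $\vec b_j=0$, $c_j=0$. Fix $s_1>n/2+1$. By the regular solution with data $u_0\in\mathcal S$ we mean the maximal solution in $\mathcal DH^{s_1}$ provided by Theorem \ref{main}.

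In this subsection $E$ is any Banach space of sequences which has a monotone norm and the Fatou property, contains the finitely supported sequences, and has polynomially bounded shifts. We say that the equation is \emph{bounded in $E^s$} if there are $\epsilon,T,R>0$ with the following property: for every $u_0\in\mathcal S$ with $\|u_0\|_{E^s}\le\epsilon$, the regular solution exists on $[0,T]$ and $\sup_{[0,T]}\|u(t)\|_{E^s}\le R$. When this fails, arbitrarily small data lead to breakdown or to norm inflation in arbitrarily short time.

\begin{theorem}\label{sharp}
Let $n\ge2$ and $s\in\R$.

(i) If the equation with $P=(\p_1u)^2$ is bounded in $E^s$, then $s>n/2+1$.

(ii) If the equations with $P=u\,\p_ju$, $j=1,\dots,n$, are bounded in $E^s$, then $E\subset\cT$. In particular, this cannot happen in $H^{s,\sigma}$ with $\sigma\le1/2$.

(iii) If $s<s_d$, the equation with $P=(\p_1u)^d$ is not bounded in $H^s$.
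\end{theorem}

The proof shows that the first nontrivial Picard iterate is unbounded, so it also excludes a smooth solution map. For the use of iterates in ill-posedness arguments, see \cite{MST,BTao}.

\medskip
\Proof{Theorem \ref{sharp}}
Suppose that the equation is bounded in $E^s$, and let $\phi\in\mathcal S$ with $\|\phi\|_{E^s}\le\epsilon$. Cover $[0,T]$ by finitely many applications of Theorem \ref{main}. We see that the regular solution with data $z\phi$ is holomorphic in $z$ near $\{|z|\le1\}$. By Cauchy's formula, its Taylor coefficients at $z=0$ are bounded by $R$ in $E^s$. If $P$ is homogeneous of degree $d$, the coefficient of $z^d$ is
\[
I(\phi)(t)=\int_0^te^{i(t-t')\cL}P(e^{it'\cL}\phi,\nabla e^{it'\cL}\phi)\,dt'.
\]
Hence $\|I(\phi)(t)\|_{E^s}\lesssim\|\phi\|_{E^s}^d$ for $\phi\in\mathcal S$ and $0\le t\le T$. When $d=2$, the associated symmetric bilinear map $I(\phi,\psi)$ is bounded too.

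(i) Let $|\eta|=1$, $\psi\in\mathcal S$ and $\psi^\lambda=\lambda^{-s}e^{i\lambda\eta\cdot x}\psi$. If $g^\lambda\to g$ in $\mathcal S$, the upper and lower limits of $\|\lambda^{-s}e^{i\lambda\eta\cdot x}g^\lambda\|_{E^s}$ are both comparable to $\|g\|$. Indeed, only the frequencies near $\lambda$ and the cubes next to the origin matter in the limit. The Galilean identity
\[
e^{it\cL}(e^{i\lambda\eta\cdot x}\psi)=e^{i\lambda\eta\cdot x-it\lambda^2a(\eta)}(e^{it\cL}\psi)(x-2t\lambda A^0\eta)
\]
shows that, for fixed $\tau_0>0$ and up to a constant of modulus one,
\[
I(\phi,\psi^\lambda)(\tau_0/\lambda)=\lambda^{-s}e^{i\lambda\eta\cdot x}g^\lambda,\qquad
g^\lambda\to\eta_1\,\psi(x-2\tau_0A^0\eta)\int_0^{\tau_0}\p_1\phi(x-2\tau A^0\eta)\,d\tau\quad\text{in }\mathcal S.
\]
Since $\psi$ and $\tau_0$ are arbitrary, we conclude that
\begin{equation}\label{nec}
|\eta_1|\,\Big|\int_L\p_1\phi\Big|\lesssim\|\phi\|_{E^s}\qquad\text{for every line $L$ parallel to }A^0\eta.
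\end{equation}

Choose $\eta$ with $\eta_1\ne0$ so that $e=A^0\eta/|A^0\eta|$ is not parallel to $e_1$. Write $x=\tau e+y$ with $y\perp e$, and let $e'\neq0$ be the component of $e_1$ orthogonal to $e$. Take Schwartz functions $\varphi_1(\tau)$, $\varphi_2(y)$ with spectra in $[-1,1]$ and in $\{1\le|\xi|\le2\}$ respectively, such that $\int\varphi_1=1$ and $e'\cdot\nabla\varphi_2(0)=1$. The function
\[
\phi^\mu=\mu^{-2}\varphi_1(\tau/\mu)\varphi_2(\mu y)
\]
has frequency comparable to $\mu$, satisfies $\|\phi^\mu\|_{E_\mu L^2}\lesssim\mu^{-n/2-1}$, and has $\int_{\R e}\p_1\phi^\mu=1$. If $s\le n/2+1$, the sums $\sum_{l=1}^{l_0}l^{-1}\phi^{2^l}$ are bounded in $E^s$, while their integrals tend to infinity with $l_0$. This contradicts (\ref{nec}).

(ii) The same computation gives $|\eta_j|\,|\int_L\phi|\lesssim\|\phi\|_{E^s}$ for each $j$. Hence $|\int_L\phi|\lesssim\|\phi\|_{E^s}$ for all lines. Take a Schwartz function $\varphi\ge0$, with spectrum in $|\xi|\le1$, such that $\varphi\ge1$ on $\{|x|\le2\sqrt n\}$. For a finitely supported sequence $c$, let $\phi=\sum_k|c_k|\varphi(x-k)$. We obtain
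\[
\|c\|_\cT\lesssim\sup_L\int_L\phi\lesssim\|\phi\|_{E^s}\lesssim\|c\|_E.
\]
By monotonicity, $E\subset\cT$. The sequence $c_{le_1}=(l\log l)^{-1}$, $l\ge2$, shows that $\ell^{2,1/2}\not\subset\cT$.

(iii) Take $\varphi\neq0$ with $\hat\varphi\in C_0^\infty(\R^n\setminus\{0\})$, and let $\phi=\lambda^{n/2-s}\varphi(\lambda x)$. These functions are bounded in $H^s$. By scaling,
\[
I(\phi)(t_0/\lambda^2)=\lambda^{d(n/2+1-s)-2}\,\Psi(\lambda x),\qquad\Psi=t_0(\p_1\varphi)^d+O(t_0^2).
\]
For small fixed $t_0$ we have $\Psi\ne0$, so the $H^s$ norm of this function is $\gtrsim\lambda^{(d-1)(n/2+1-s)-1}$. The exponent is positive when $s<s_d$.
\done

\end{document}
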